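# A bound of exponent 5/4 for prime power torsion on elliptic curves over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that a point of prime power order on an elliptic curve over a number field of degree $d$ has order $O_\varepsilon(d^{5/4+\varepsilon})$, with an effective constant. The formal immersion criterion is replaced by three inequalities between heights on $X_1(p^n)$.

## 1 Introduction

Let $E$ be an elliptic curve over a number field of degree $d$, with a rational point of order $p^n$. After the uniform boundedness theorem [Merel 96], Oesterlé proved $p\le(1+3^{d/2})^2$ (see [DKSS 23]). Parent bounded $p^n$ effectively in [Parent 96]; the final version [Parent 99] gives $p^n\le 65(3^d-1)(2d)^6$ for $p\ge5$. These exponential bounds are the best unconditional ones that I know of in the literature. A bound $O(d\log d)$ holds when $j(E)$ is integral [Hindry-Silverman 99], and $p\le 3d+1$ follows for large $d$ from conjectures on analytic ranks [Derickx-Stoll 25]. We prove unconditionally (Corollary 4) that
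$$p^n\le C(\varepsilon)\,d^{5/4+\varepsilon}.$$

Several ideas are borrowed. Heights are combined with the winding quotient in [Parent 18]. Auxiliary divisors on the square of a curve go back to Mumford and Vojta. Section 3 combines the method of [Hindry-Silverman 99], Chabauty–Coleman integration and [Borisov-Gunnells 01]. Lemma 9 adapts the characterization of modular curves by Hecke stability in [Edixhoven 98], and Ogg's use of supersingular points. The appendix uses the usual mollifier method.

## 2 Outline of the proof

Put $N=p^n$. Let $X=X_1(N)_{/\mathbb Q}$, let $Y$ be its open part, which classifies pairs $(E,P)$, and let $J$ be its Jacobian. Let $V\asymp N^2$ be the degree of $j:X\to\mathbb P^1$. Fix $\delta>0$. We suppose that a point $(E,P)$ of $Y$ has residue field $K$ of degree
$$d\le N^{4/5-\delta},\tag{1}$$
and we derive a contradiction for large $N$. Let $D$ be the Galois orbit of this point and $h$ the absolute logarithmic height of $j(E)$. We write $a\lesssim b$ if $a\ll_\varepsilon N^\varepsilon b$ for every $\varepsilon>0$. All constants are effective.

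**Proposition 1** *The number $j(E)$ is not integral, and $h\gtrsim N^3/d^2$.*

Thus $h\ge N^{7/5}$, and the diamond group $G=(\mathbb Z/N)^\times/\pm1$ acts freely on $GD$. Let $G'$ be the stabilizer of $D$ and $s\le d$ its order. Let $G_0\subset G$ be the image of the units congruent to $1$ modulo $p^{n-1}$.

We may assume that $G_0\not\subset G'$. Otherwise $n\ge2$, and $(E,pP)$ has degree at most $d/p$. Passing to this point preserves (1) and does not decrease $N/d$, so the level stays large.

By the Manin–Drinfeld theorem, any divisor defines a class in $J(\overline{\mathbb Q})\otimes\mathbb R$ once cusps are subtracted. Let $\langle\,,\rangle$ be the Néron–Tate pairing, and put
$$\kappa=\frac{\langle D,D\rangle}{dh},\qquad Z=\bigcup_{\eta\in G/G'}\eta D\times\eta D,\qquad\text{so that } |Z|\asymp \frac{d^2N}{s}.$$
The arithmetic input is Kato's theorem: *if $f$ is a newform of weight 2 with $L(f,1)\ne0$, the associated abelian variety has finitely many points over $\mathbb Q$* ([Kato 04], Corollary 14.3, with Shimura's theorem on the conjugates of $f$). It is used for Proposition 1, and it also forces $\kappa$ to be small.

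**Proposition 2** *We have $\kappa\lesssim \dfrac dN\min(\sqrt s,N^{1/5})$.*

When $\kappa$ is small, the conjugates of our point are congruent to one another modulo large ideals. This bounds the height.

**Proposition 3** *If $\kappa\le1/100$, then $h\lesssim N+\dfrac{Nd}{s}\max(\kappa,d/N)^2$.*

Proposition 2 gives $\kappa\lesssim N^{-\delta}$, so Proposition 3 applies. Together the three statements give $N^3/d^2\lesssim N+d^3/N$, which contradicts (1). Hence:

**Corollary 4** *For every $\varepsilon>0$ there is an effective constant $C(\varepsilon)$ with the following property. If an elliptic curve over a number field of degree $d$ has a rational point of prime power order $p^n$, then*
$$p^n\le C(\varepsilon)\,d^{5/4+\varepsilon}.$$

**Remarks** Curves with complex multiplication show that the exponent cannot be less than $1$, and $1$ is the expected value. I do not reach it. Nor does the corollary bound the whole torsion group polynomially, since orders with several prime factors are not treated.

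## 3 Proof of Proposition 1

Let $v$ be a place of $K$, of local degree $d_v$. Put $J_v=\log^+|j(E)|_v$ if $v$ is finite. Put $J_v=2\pi\operatorname{Im}\tau_v$, with $\tau_v$ a reduced period, if $v$ is infinite. When $J_v>0$, write $E=\mathbb G_m/q^{\mathbb Z}$ and $|P|_v=|q|_v^{t_v/N}$. This defines $t_v\in\mathbb Z/N$ up to sign. We write $e(z)=e^{2\pi iz}$.

**Lemma 5** *We have $h\gg N/d$, and $\sum_{t_v=\pm t}d_vJ_v\ll dh/N$ for each $t$. A positive proportion of the units $t$ are of the form $\pm t_v$ with $v$ finite.*

**Proof** Write the Néron function as $\lambda_v(aP)=\frac12B_2(at_v/N)J_v+\epsilon_v(aP)$, and put
$$W_v(t)=NJ_v\sum_{k\ne0,\ kt_v=t}(2\pi k)^{-2},\qquad\hat\epsilon_v(t)=\sum_{a\ne0}e(-at/N)\epsilon_v(aP).$$
Since $\sum_v d_v\lambda_v(aP)=0$ for $a\ne0$, we have
$$\sum_vd_v\big(W_v(t)+\hat\epsilon_v(t)\big)=dh/12+O(d).\tag2$$
At a finite place $\epsilon_v\ge0$, and its sum over $E[N]\setminus\{0\}$ is $-\log|N|_v$. At an infinite place
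$$\epsilon_v(z)=\sum_{k\ge1}\frac1k\sum_{l\in\mathbb Z}e^{-2\pi k|\operatorname{Im}(z+l\tau_v)|}\cos\big(2\pi k\operatorname{Re}(z+l\tau_v)\big).$$
Each inner sum is positive definite. The terms $k\le N^2$ total $O(\log N)$ at $0$, and the others total $O(1/N)$ at a nonzero $N$-torsion point. So $\hat\epsilon_v\ge-O(\log N)$, and (2) gives $\sum_v d_vW_v(t)\ll d(h+\log N)$. Taking $t=t_v$ with $v$ infinite gives $h\gg N/d$, and the second assertion follows.

As $\hat\epsilon_v$ has mean zero, $|\hat\epsilon_v|$ has mean $O(\log N)$. The mean of $\sum_{v\mid\infty}d_vW_v$ is $O(d^2h/N)$. Hence, for all but $o(N)$ values of $t$, the finite $W_v(t)$ contribute at least $dh/13$ to (2). If $t$ is a unit, the terms with $|k|>k_0$ contribute $O(dh/k_0)$. So almost every unit is $kt_v$ with $v$ finite and $k$ bounded. $\square$

For $t\in G$, let $c_t$ be the rational cusp $(\mathbb G_m/q^{\mathbb Z},q^{t/N})$. Its parameter is $q^{1/N}$, so the formula
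$$\log m_t=\frac1N\sum_{v\text{ finite},\ t_v=\pm t}d_vJ_v$$
defines an integer $m_t$. By Lemma 5, $\log m_t\ll dh/N^2$, and $m_t>1$ for a positive proportion of $t$. A given prime divides at most $d$ of the $m_t$.

Put $\tilde m_t=m_tm_{\gamma t}$, where $\gamma=1+p^{n-1}$. Fix $0<\varepsilon<1/50$ and put $k=\lfloor N^{1-3\varepsilon}/d\rfloor$.

**Lemma 6** *Let $\ell\le N^\varepsilon$ be a prime other than $p$. For all but $O(N^{1-2\varepsilon})$ values of $t$, the number $\tilde m_t/\tilde m_{t/\ell}$ is an $\ell$-adic unit whose logarithm has valuation at least $k/2$.*

**Proof** Put $Q=T_\ell D-D-\ell\langle\ell\rangle D$. By the Eichler–Shimura relation, $Q$ has degree zero on each residue disc modulo $\ell$. For a differential $\omega$ with at most simple poles at the cusps, define $\int_Q\omega$ by integrating on each disc, using the Iwasawa logarithm. By Kato's theorem this integral vanishes on the span $S^e$ of the newforms with $L(f,1)\ne0$ and their old translates.

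Let $u$ be a modular unit of order $r_t$ at $c_t$, whose other zeros and poles are cusps of width 1. Put $u'(z)=u(T_\ell z)u(z)^{-1}u(\langle\ell\rangle z)^{-\ell}$. On the Tate curve one checks that $u'$ has order $(\ell-1)(r_t-r_{\ell t})$ and leading coefficient $\pm1$ at $c_t$, and order $0$ at the other cusps. In each fibre of the model of [Katz-Mazur 85], the $c_t$ pass through smooth points of a single component. So $\operatorname{div}u'$ has no vertical part, and
$$u(Q)=u'(D)=\pm\prod_t(m_t/m_{t/\ell})^{(\ell-1)r_t}.\tag3$$

Let $s_a=(2\pi i)^{-1}\partial_z\log\vartheta(a/N,\tau)$ be the Eisenstein series of weight 1. The main theorem of [Borisov-Gunnells 01] says that *each $s_as_b$ is the sum of an Eisenstein series and an element of $S^e$*. For $\chi$ odd and primitive modulo $N$, put $E_\chi=2N\sum_a\bar\chi(a)s_a$. This form is $\ell$-integral. Its value at $c_t$ is $\pm2N\chi(t)B_{1,\bar\chi}$, and it vanishes at the cusps of width other than $1$ and $N$. Eisenstein differentials are combinations of logarithmic derivatives of units, so (3) gives
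$$\int_QE_\chi E_{\chi'}\frac{dq}q=4N^3(\ell-1)B_{1,\bar\chi}B_{1,\bar\chi'}\sum_{t\in G}\chi\chi'(t)\log_\ell\frac{m_t}{m_{t/\ell}}.\tag4$$

The matrix (4) is $\ell$-adically close to one of small rank. Consider a residue disc on which $T_\ell D$ has degree $b$, with a parameter $z$ defined over $\mathbb Z_\ell^{\rm nr}$. The points of $Q$ in this disc satisfy $\operatorname{ord}z\ge1/b$. So $\int_Qz^{i-1}dz$ has valuation at least $i/b-\log i/\log\ell$, which is at least $k$ for $i\ge2kb$. Modulo $\ell^k$, the disc therefore sees only the first $2kb$ coefficients of each factor. Since $\sum b=(\ell+1)d$, the matrix (4) is congruent modulo $\ell^k$ to one of rank $O(\ell dk)$.

The algebraic integers $NB_{1,\chi}$ have as product a nonzero rational integer of size at most $N^{2N}$. So only $O(N\log N/k)$ of them have valuation above $k/8$. Consider, on the span of our characters, the bilinear form
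$$(\phi,\phi')\mapsto\sum_t\phi(t)\phi'(t)\log_\ell(m_t/m_{t/\ell}).$$
Its matrix is thus congruent modulo $\ell^{3k/4}$ to one of rank $O(N^{1-2\varepsilon})$.

The odd extension of $\delta_t-\delta_{\gamma t}$ is a combination of these characters, with denominators dividing $\varphi(N)$. On such functions with disjoint supports the form is diagonal, with entries $\log_\ell(\tilde m_t/\tilde m_{t/\ell})$. From any set of values of $t$ one can keep a third so that the supports are disjoint. So only $O(N^{1-2\varepsilon})$ of these logarithms have valuation below $k/2$. Finally, $\ell$ divides at most $2d$ of the $\tilde m_t$. $\square$

Suppose that $\tilde m_t=\tilde m_{t/\ell}$ for every such $\ell$ and every non-exceptional $t$. There are $\gg_\varepsilon N$ integers $a<N/2$ composed of these primes. For each of them, $\tilde m_t=\tilde m_{t/a}$ for all but $o(N)$ values of $t$. Then some value $\tilde m_t>1$ is taken $\gg_\varepsilon N$ times, whereas it can be taken at most $2d$ times.

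So Lemma 6 applies to some ratio $r\ne1$. Then $r^{2\ell-2}\equiv1\pmod{\ell^{k/2}}$, and hence $k\ll\ell dh/N^2$. This proves Proposition 1. $\square$

## 4 Lemmas on heights and correspondences

From now on, places are those of a large number field, and $\sum_v$ includes the usual normalizing weights. We use the intersection theory of adelic line bundles, with the induction formula [Chambert-Loir-Thuillier 09] and the Hodge index theorem on curves [Yuan-Zhang 17]. The latter says that the pairing is negative semidefinite in degree zero, and equals $-\langle\,,\rangle$ for flat metrics.

Let $\bar H=j^*\mathcal O(1)$, with the metrics given by $\log^+|j|_v$. Let $\bar M=\bar H\boxtimes\bar H$ on $X\times X$. Both are nef, and $\bar H^2=\bar M^3=0$.

For $z\in Y(\overline{\mathbb Q})$ and each $v$, choose an open disc $\mathbb D_z\subset X_v^{\rm an}$ centred at $z$ as follows. Here $w$ is the width of the nearby cusp and $c$ is a small constant.

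- If $v\nmid p\infty$, take the residue disc.
- If $v\mid p$ and $|j(z)|>1$, take the Tate disc, with parameter $q^{1/w}$.
- If $v\mid p$ and $|j(z)|\le1$, take the disc of radius $|N|^3$ in the deformation space of the reduced elliptic curve.
- If $v\mid\infty$, take the hyperbolic disc of radius $c$ when $\operatorname{Im}\tau_v\le3$, and the disc of radius $c/w$ in $q^{1/w}$ otherwise.

In the third case, the torsion point extends over the disc of radius $|N|^2$ by Hensel's lemma. The smaller disc embeds in $Y$. Indeed, an automorphism of the reduced curve that preserves it has order at most 6, so Hensel's lemma gives it a fixed point in the larger disc. It then cannot preserve the torsion point unless it is trivial. At finite places our discs are equal or disjoint, and $G$ permutes them.

Let $u_z$ be a coordinate identifying $(\mathbb D_z,z)$ with the unit disc and its origin. Let $g_z=-\log|u_z|$, extended by zero, and $\bar z=(z,(g_z)_v)$. Put
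$$\Omega_z=-\bar z^{\,2},\qquad i(z,z')=\sum_vg_z(z')\ge0.$$

**Lemma 7** *Let $x\in GD$.*

1. *$\Omega_x=(1/6+o(1))h$. If $j(z)$ is a root of unity, then $\Omega_z=O(\log N)$.*
2. *$i(x,\eta x)\ll h\log N/N$ if $\eta\in G$ and $\eta^6\ne1$.*
3. *$\Omega_x-\sum_y i(x,y)=(\kappa+O(d/N))h$, where $y$ runs over the other conjugates of $x$.*
4. *$\langle D,\eta D\rangle\le O(d^2h/N)$ if $\eta\notin G'$.*

**Proof** The Kodaira–Spencer isomorphism and the Tate curve give
$$|dj/du_z|_v(z)=|j|^{2/3}|j-1728|^{1/2}\max(1,|j|)^{1/w-1/6},$$
up to a factor $N^{O(1)}$ when $v\mid p\infty$. The sum of the logarithms is $\bar z^2$. For $z=x$, Lemma 5 gives $\sum_vJ_v/w\ll h\log N/N$. This proves 1.

If $\eta x\in\mathbb D_x$ and the disc is not cuspidal, then $\eta$ comes from an automorphism of an elliptic curve, so $\eta^6=1$. In a cuspidal disc, $\eta$ multiplies $q^{1/w}$ by a nontrivial $N$-th root of unity. So $g_x(\eta x)\le J_v/w$, up to $O(\log N)$ at $v\mid p\infty$. This proves 2.

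Let $D_1,D_2$ be translates of $D$. The intersection number of the classes $\bar D_i-(d/V)\bar H$ is $-\langle D_1,D_2\rangle$ minus the sum of the energy pairings of their curvature measures. These measures vanish for $v\nmid p\infty$. For $v\mid\infty$ their energy is $O(d^2\log N)$, by the Poincaré inequality that follows from Selberg's bound $\lambda_1\ge3/16$.

For $v\mid p$, the measures are Galois invariant and supported on the complement of the union of all our discs. This complement is connected. Its image under $j$ lies within distance $O(\log N)$ of the Gauss point, and $j$ does not decrease lengths. So it lies within $O(\log N)$ of the preimages of the Gauss point. These form at most $n+1$ Galois orbits ([Katz-Mazur 85], 13.5). Up to conjugation, any two of its points are therefore joined by a path of length $O(\log^2N)$. Averaging unit flows along such paths bounds the energy by $O(d^2\log^2N)$. Thus
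$$\langle D_1,D_2\rangle=-\bar D_1\cdot\bar D_2+O\big(d^2(h/V+\log^2N)\big).$$
Since $\bar z\cdot\bar z'=i(z,z')+O(1)$ for $z\ne z'$, assertions 3 and 4 follow. $\square$

**Lemma 8** *The space $H^0(X,kH)$ is spanned over $\mathbb Q$ by sections of sup norm at most $1$ at the finite places and $N^{O(k)}$ at infinity.*

**Proof** By [Khuri-Makdisi 12], Theorem 5.1, products of Eisenstein series of weight 1 span the forms on $\Gamma(N)$ in each weight $\ge2$. After multiplication by $2N$, the standard such series have expansions over $\mathbb Z[\zeta_N]$ at all cusps, and size $N^{O(1)}$ on the standard fundamental domain. Divide the products of weight $12k$ by the $k$-th power of the discriminant, multiply by powers of $\zeta_N$, and take traces to $\mathbb Q(X)$. $\square$

For a divisor $C$ on $X\times X$ of bidegree $(d_1,d_2)$, put $b_C=d_1+d_2$, and let $[C]\in\operatorname{End}J$ be its class. Put $(u,u')=\operatorname{tr}(u^\dagger u'\mid H^1)$, with norm $\|\cdot\|$. Then
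$$C\cdot C'=d_1d_2'+d_2d_1'-([C],[C']).$$
An irreducible curve satisfies $C^2\ge-O(Vb_C)$ by adjunction. So, for distinct irreducible curves and real weights,
$$\Big\|\sum w_C[C]\Big\|^2\ll\Big(\sum|w_C|b_C\Big)^2+V\sum w_C^2b_C.\tag5$$
Call a $\mathbb Q$-irreducible curve *small* if it is not a union of fibres and $b_C\le V/1000$. Let $\Delta$ be the diagonal.

**Lemma 9**

1. *A small curve is the Hecke correspondence attached to an element of $GL_2(\mathbb A_f)$.*
2. *The class $\tau M-\Delta$ is nef for some $\tau\lesssim1/N$.*
3. *If $U=\sum n_CC$ is an effective sum of small curves and $b_U\le2V$, then $\sum n_C^2b_C\lesssim V+\|[U]\|^2/V$.*
4. *On the newforms $f$ with primitive character $\chi$, a small curve acts by a signed sum of terms $\chi(a)a_k(f)$ or $\chi(a)\overline{a_k(f)}$, with $k\le V$ and $\sum k\ll b_C$.*

**Proof** 1. Take $\ell\in\{2,3\}$ different from $p$. The operator $T_\ell$ is central in $\operatorname{End}_{\mathbb Q}J$ [Ribet 80], so
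$$T_\ell C(z)+CT_\ell(z')\sim CT_\ell(z)+T_\ell C(z').$$
These divisors have degree at most $8b_C$, while the gonality of $X$ is at least $7V/800$ [Abramovich 96]. So they are equal, and $T_\ell C=CT_\ell$ as correspondences.

Consider the finite set of points of $Y(\mathbb C)$ at which a branch of $C$ ramifies or takes a cuspidal value. It is stable under the transpose of $T_\ell$, hence empty. The same holds for the transpose of $C$. So each component of $C$ is étale over both copies of $Y$. It comes from an automorphism of the upper half plane that commensurates $\Gamma_1(N)$, that is, from an element of $GL_2^+(\mathbb Q)$.

2\. We must show that $C\cdot\Delta\lesssim Nb_C$ for every $\mathbb Q$-irreducible $C$. This is clear for fibres and for $\Delta$, and it follows from (5) if $C$ is not small. So let $C\ne\Delta$ be a component of a Hecke correspondence. The cusps, $O(N\log N)$ in number, contribute at most $b_C$ each. The other intersections are transverse.

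The curve $C$ is described by two pairs $(\Lambda_i,P_i)$ in a real plane whose complex structure varies. Scale them so that the lattices $\Lambda_i^+=\Lambda_i+\mathbb ZP_i$ have covolume 1. An intersection point is given by an elliptic element $\alpha$ of determinant 1 that carries the first pair to the second. We count these on the cover of $C$ attached to $\Gamma(Q)\subset SL(\Lambda_1^+)$, with $Q$ sufficiently divisible.

To $\alpha$ attach a shortest vector $v\in\Lambda_1^+$, and $v'=\alpha v$. Then $\omega=v\wedge v'$ satisfies $0<|\omega|\le2$. The pair $(v,v')$ leaves $O(1/|\omega|)$ choices for $\alpha$, since $|\operatorname{tr}\alpha|<2$.

Fix $v$, and write $\Lambda_2\cap\mathbb Rv=\mathbb Z\beta v$. The class of $v'$ modulo $\Lambda_2$ is determined. So $\omega=N\xi/\beta$, with $\xi$ in a fixed class $\xi_0\in N^{-1}\mathbb Z/\mathbb Z$. For each $\omega$ there are $Q|\omega|/\beta$ vectors $v'$ modulo the stabilizer of $v$.

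Multiplying $v$ by a unit $a$ modulo $Q$ preserves $\beta$ and multiplies $\xi_0$ by $a^2$. On average over $a$, there are $O(\beta/N)$ values of $\xi$ with $0<|\xi|\le2\beta/N$. So on average each class of $v$ gives $O(Q/N)$ points. The sum of $Q$ over these classes is comparable to the degree of the cover over the $j$-line. This leaves $O(Vb_C/N)$ points on $C$.

3\. Put $\Sigma=\sum n_C^2b_C$. Choose a prime $\ell\le\log^3N$, prime to $6p$, such that the curves whose isogeny degree is divisible by $\ell$ carry $o(\Sigma)$. Let $U'$ be the sum of the other terms. By (5), $\|[U-U']\|^2\le o(V\Sigma)+O(V^2)$.

Modulo $\ell$, the curves of $U'$ are étale correspondences of $Y$. The map $\Phi=\langle\ell\rangle^{-1}\mathrm{Frob}^2$ is inseparable, so $U'$ and $\Phi U'$ have no common component. It fixes the $(\ell-1)V/12$ supersingular points, and $\Phi^\dagger\Phi=\ell^2$. Hence
$$\ell V\Sigma\ll U'\cdot\Phi U'\le\ell^2b_U^2+\ell\,\|[U']\|^2.$$
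The assertion follows by the triangle inequality.

4\. Away from $p$, the correspondence is a cyclic isogeny operator $\sum_{r^2\mid k}\mu(r)\langle r\rangle T_{k/r^2}$. At $p$ it is given by two pairs $\Lambda_i\subset\Lambda_i^+$ in $\mathbb Q_p^2$. Put $\mathcal H_i=\operatorname{Hom}(\Lambda_i^+,\Lambda_i)$.

Suppose that $p^{n-1}=\xi_1-\xi_2$ with $\xi_i\in\mathcal H_i$. Both determinants vanish modulo $p^n$, so $1+c\xi_1$ is invertible whenever $1+cp^{n-1}$ is. It fixes $P_1$ and multiplies $P_2$ by $1+cp^{n-1}$. So $G_0C=C$, and $C$ kills our forms.

Otherwise, duality for the trace form gives an element $\xi$ of unit trace with $\xi\Lambda_i\subset p^n\Lambda_i^+$ for $i=1,2$. Its eigenlines split both pairs, and the unit eigenline carries $P_1$ and $P_2$. The component at $p$ is then a diamond operator times a power of $U_p$ or of its transpose. $\square$

## 5 Proof of Proposition 2

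Let $\mathcal F$ be the set of newforms of weight 2 and level $N$ whose character $\chi$ is primitive and trivial on $G'$. Put
$$\|f\|^2=\int_X|f|^2dx\,dy,\qquad\beta(f)=\|f\|^{-2}\int_X\log^+|j|\,|f|^2dx\,dy,\qquad\theta=\min(1,N^{2/5}/s).$$
The following lemma is proved in the appendix.

**Lemma 10** *We have $\beta(f)\lesssim1$ on $\mathcal F$. There are numbers $A(f)$, for $f\in\mathcal F$, with $A(\bar f)=\overline{A(f)}$, such that:*

1. *$A(f)$ is real and $A(f)\gtrsim1$ when $L(f,1)=0$;*
2. *$\sum_f|A(f)|^2\lesssim\theta^2V$;*
3. *for $a\in G$ and $k\le V$, both $\big|\sum_fA(f)\chi(a)a_k(f)\big|$ and $\big|\sum_fA(f)\chi(a)\overline{a_k(f)}\big|$ are $\lesssim kN$.*

Extend $A$ and $\beta$ by zero, so that they become elements of the real Hecke algebra. Since $G_0\not\subset G'$, Lemma 7(4) shows that the $G_0$-invariant part of $D$ has height at most $\frac12\langle D,D\rangle+O(d^2h/N)$. By Kato's theorem, the rest of $D$ lies on the $f\in\mathcal F$ with $L(f,1)=0$. Therefore
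$$\kappa\lesssim\frac dN+\frac{\langle AD,D\rangle}{dh}=\frac dN+\frac d{|Z|h}\sum_{(x,y)\in Z}\langle Ax,y\rangle.\tag6$$
We bound this sum by the Hodge index theorem on a curve through $Z$.

**The line bundle.** Let $\mathcal L$ be the pull-back to $X\times X$ of the Poincaré bundle whose canonical height is $\langle Ax,y\rangle$. Then $\mathcal L\cdot C=(A,[C])$ and $\mathcal L^2=-\|A\|^2$. At infinity take the canonical metric. Its curvature is a sum of terms $A(f)\|f\|^{-2}f(x)\overline{f(y)}\,dx\wedge d\bar y$ and their conjugates, so its square is a negative measure.

At the finite places we use a model. Take a number field over which $Z$ and the cusps are rational and the minimal regular model $\mathcal X$ is strictly semistable. A multiple of the Abel–Jacobi map sends $\mathcal X^{\rm sm}$ to the identity component of the Néron model. The Poincaré biextension then extends $\mathcal L$ to $\mathcal X^{\rm sm}\times\mathcal X^{\rm sm}$ [Moret-Bailly 85]. It extends further, uniquely, to a small resolution of $\mathcal X\times\mathcal X$ [Gross-Schoen 95], because the complement has codimension 2.

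The resulting $\bar{\mathcal L}$ has height $\langle Ax,y\rangle$ on $Z$, and it is trivial along the cuspidal fibres. On each vertical component it has degree zero on the general fibres of the projections. Its self-intersection there is thus $\le0$, by the Hodge index theorem for surfaces. So $c_1(\bar{\mathcal L})^2\le0$ at every place.

An open disc with a rational centre reduces to a smooth point of $\mathcal X$. Hence, at the finite places, $\bar{\mathcal L}$ has no curvature on $\mathbb D_x\times\mathbb D_y$ for $(x,y)\in Z$, nor where one of the two $j$-invariants has absolute value $>1$.

Computing with the section $1$ of $M$ therefore leaves only archimedean integrals. For $C$ defined over $\mathbb Q$, the class $[C]$ acts on each $f\in\mathcal F$ by a scalar, and we obtain
$$\bar{\mathcal L}^2\cdot\bar M=-2(\beta A,A),\qquad\lambda_C:=\bar{\mathcal L}\cdot\bar M\cdot C=2(\beta A,[C]).\tag7$$
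Conjugate geometric components contribute equally to $\lambda_C$ and to $\mathcal L\cdot C$.

**The auxiliary curve.** We have $\dim H^0(M)\gg V^2$ and $|Z|=o(V^2)$. Lemma 8 and Siegel's lemma ([Bombieri-Gubler 06], §2.9) give a nonzero section $F$ of $M$ over $\mathbb Q$ that vanishes on $Z$. Its sup norms are at most $1$ at the finite places and $e^{h_F}$ at infinity, where
$$h_F\ll\log N+|Z|h/V^2\ll h.$$
Write $\operatorname{div}F=\sum n_CC$, with $C$ geometrically irreducible. Then $\sum n_Cb_C=2V$ and $\sum n_C[C]=0$.

The $\mathbb Q$-components that are neither small nor fibres have bounded multiplicity. By (5), the class of their sum has norm $O(V)$. The same then holds for the small part, and Lemma 9(3) gives $\sum n_C^2b_C\lesssim V$, with fibres omitted. So (5) and (7) give
$$\sum n_C|\lambda_C|\lesssim\theta V^{3/2}.\tag8$$
Put $\delta_C=\mathcal L\cdot C/(Vb_C)$. Then
$$|\delta_C|\lesssim1/N.\tag9$$
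Indeed, $\delta_C=0$ for fibres. For components of small curves use Lemmas 9(4) and 10(3). For the others use (5) and Lemma 10(2).

On the normalization of $C$, the bundle $\bar{\mathcal N}_C=\bar{\mathcal L}-\delta_C\bar M$ has degree zero. So
$$0\le E_C:=-\bar{\mathcal N}_C^2\le-\bar{\mathcal L}^2\cdot C+2\delta_C\lambda_C.$$
Since $c_1(\bar{\mathcal L})^2\le0$, the induction formula gives
$$-\bar{\mathcal L}^2\cdot\operatorname{div}F\le2(\beta A,A)+\|A\|^2h_F.$$
It also gives $\bar M^2\cdot\operatorname{div}F\le2V^2h_F$. With (8) and (9) we get
$$\sum n_CE_C\lesssim\theta V+|Z|h/V.\tag{10}$$

**Green functions at $Z$.** Let $z=(x,y)\in Z$, and let $\mu=\mu(z)\le2V$ be the multiplicity of $F$ at $z$. Put $u_2=j_2-j(y)$ and $u_1=j_1-j(x)+cu_2$. Choose the integer $c\in[0,\mu]$ so that $F(0,u_2)=\alpha u_2^\mu+\cdots$ with $\alpha\ne0$.

By the formula for $dj/du_z$ and the inverse function theorem, $(u_1,u_2)$ are coordinates on polydiscs inside $\mathbb D_x\times\mathbb D_y$, of radii $\rho_v\le1$ with $\sum_v\log(1/\rho_v)\ll h$. On these we have $|F|\le S_v$, with $\sum_v\log S_v\ll h$. Put $\alpha_v=|\alpha|_v\rho_v^\mu/S_v\le1$, and at infinity multiply this number by $N^{-10}$. By the product formula, $\sum_v\log(1/\alpha_v)\ll\mu h$.

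Put $r_v=\rho_v\alpha_v^2$. By Rouché's theorem or the Newton polygon, the part of $\operatorname{div}F$ in
$$|u_1|<r_v,\qquad|u_2|<\rho_v\alpha_v$$
is finite of degree $\mu$ over the $u_1$-disc, and $z$ is its only point above $0$.

On the normalization of $C$, let $\bar W_{C,z}$ be the part of $\operatorname{div}u_1$ above $z$, with Green function $\log(r_v/|u_1|)$ on this region and $0$ outside. If $\mu_C$ is its degree, then $\sum_Cn_C\mu_C=\mu$ and
$$\bar W_{C,z}^2=\mu_C\sum_v\log r_v\ge-O(\mu_C\mu h).$$
Divisors attached to distinct points have nonnegative intersection, since their Green functions and curvatures are nonnegative. On these polydiscs the metrics of $\bar{\mathcal L}$ and $\bar M$ are flat at the finite places, and their potentials vary by $O(1)$ at infinity. So
$$\bar{\mathcal L}\cdot\bar W_{C,z}=\mu_C(\langle Ax,y\rangle+O(1)),\qquad\bar M\cdot\bar W_{C,z}=\mu_C(2h+O(1)).$$

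**Conclusion.** Put $\bar Z_C=\sum_z\mu(z)^{-1}\bar W_{C,z}$, and let $z_C$ be its degree. Then $\sum n_Cz_C=|Z|$, and
$$\frac{z_C}{Vb_C}\le\frac{|GD|}V\ll\frac d{sN}.$$
So the class $\bar Z_C-\frac{z_C}{Vb_C}\bar M$, of degree zero, has self-intersection at least $-O(z_Ch)$. The Cauchy–Schwarz inequality gives
$$|\bar{\mathcal N}_C\cdot\bar Z_C|\ll\sqrt{E_Cz_Ch}+\frac d{sN}\big(|\lambda_C|+|\delta_C|\,\bar M^2\cdot C\big).$$
Sum with the weights $n_C$, and use (8), (9), (10) and $h\ge N^2/d$. We find
$$\sum_{(x,y)\in Z}\langle Ax,y\rangle\lesssim|Z|h/N+\sqrt{\theta V|Z|h}.$$
By (6) and Proposition 1,
$$\kappa\lesssim d/N+\sqrt{\theta sN/h}\lesssim(d/N)\sqrt{\theta s}.\qquad\square$$

## 6 Proof of Proposition 3

Let $G''$ be a set of representatives of $G'$ modulo its 6-torsion. Since $G$ is cyclic, $|G''|\ge s/6$. Let $\Gamma$ be the sum of the graphs of the elements of $G''$, and put $Z^0=Z\setminus\Gamma$. For $z=(x,y)\in Z^0$, put $i(z)=\sum_{\eta\in G''}i(\eta x,y)$. Parts 1, 2 and 3 of Lemma 7 give
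$$\sum_{z\in Z^0}i(z)\ge\sigma|Z|h,\qquad\text{where }\sigma=\frac{|G''|}{7d}.\tag{11}$$

Put $\kappa_*=\max(\kappa,d/N,s/d)$, and let $c$ be a small absolute constant. Let integers $m,k,\mu$ tend to infinity in fixed ratios, with $k$ close to $c\sigma m$ and $\mu$ close to $ck/\kappa_*$. Then $k,\mu\le m/2$.

Blow up $Z^0$, with exceptional divisor $\mathcal E$. The class $\frac k2M-m\Gamma$ is nef, by Lemma 9(2) and (1). The class $\frac k2M-\mu\mathcal E$ is ample, because $Z^0\subset GD\times GD$ and $\mu|GD|<kV/4$. By Serre vanishing, the sections of $kM$ that vanish to order $m$ along $\Gamma$ have arbitrary jets of order $<\mu$ on $Z^0$.

We use the following form of the product formula. Let $l_1,\dots,l_r$ be independent linear forms on $H^0(kM)$. Let $\phi_i$ be the sum over $v$ of the logarithms of the norms of $l_i$ on the common kernel of the preceding forms. Evaluating a nonzero determinant on products of the sections of Lemma 8 gives, for large $k$,
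$$\sum_i\phi_i\ge-O(rk\log N).\tag{12}$$

**Forms along $\Gamma$.** Filter by the order of vanishing $a<m$ along each graph in turn. Each graded piece has dimension $O(mV)$. It is detected by the $a$-th Taylor coefficients at points $(z,\eta z)$ with $j(z)$ a root of unity. By Cauchy's inequality and Lemma 7(1), these forms have $\phi_i\le O(m\log N)$. In total they contribute at most $O(sm^3V\log N)$.

**Forms on $Z^0$.** Next take all the Taylor coefficients on $Z^0$, in increasing total order $\nu<\mu$. They are independent, by the vanishing theorem above.

Let $F$ vanish to order $m$ along $\Gamma$ and to order $\nu$ on $Z^0$. Fix $z=(x,y)\in Z^0$ and a finite place. On $\mathbb D_x\times\mathbb D_y$, trivialize $M$ by a frame of norm 1. Divide $F$ by the $(m-\nu)$-th power of the equation of each graph that meets this polydisc. The quotient $F_1$ has the same sup norm. It vanishes to order $\nu$ at every pair of conjugates of $x$ in the polydisc, including the pairs on $\Gamma$.

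Let $f_1(u_x)$ and $f_2(u_y)$ be the monic polynomials whose roots are the conjugates of $x$ in the two discs. For $a+b=\nu$, consider
$$\frac{F_1\,du_x\,du_y}{u_xf_1^a\cdot u_yf_2^b}.$$
The sum of its residues is bounded by $\sup|F_1|$. Every residue other than the one at $z$ involves only coefficients of order $<\nu$, and so vanishes. The coefficient $c_{ab}$ of $u_x^au_y^b$ in $F$ therefore satisfies
$$\log\frac{|c_{ab}|}{\sup\|F\|}\le-(m-\nu)\sum_{\eta\in G''}g_{\eta x}(y)-a\sum_{x'\ne x}g_x(x')-b\sum_{y'\ne y}g_y(y'),$$
where $x'$ and $y'$ run over the conjugates of $x$.

At infinity, shrink $\mathbb D_x$ by a constant factor, divide only by the graphs that pass close to $z$, and replace $f_1,f_2$ by Blaschke products. The same inequality then holds up to $O(ms+\nu d)$.

Passing to global frames adds $2kh+a\Omega_x+b\Omega_y$. By Lemma 7(3), the form in question has
$$\phi_i\le2kh+O(\mu\kappa_*h+ms)-\tfrac m2\,i(z).$$
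Here $ms=o(m\sigma h)$. If $c$ is small enough, (11) shows that these forms contribute at most $-\frac18\mu^2m\sigma|Z|h$ in total.

Now (12) gives $\mu^2m\sigma|Z|h\ll sm^3V\log N$. Since $\sigma\asymp s/d$, $\mu\asymp\sigma m/\kappa_*$ and $|Z|\asymp d^2N/s$, this reads
$$h\ll\kappa_*^2\,\frac{Nd}s\log N.$$
If $\kappa_*=s/d$, the right side is at most $N\log N$. This proves Proposition 3. $\square$

## 7 Appendix: proof of the analytic lemma

We prove Lemma 10.

No $f\in\mathcal F$ has complex multiplication. Indeed, its component at $p$ is a principal series with one unramified character. A self-twist would force the even character $\chi$ to equal an odd quadratic character. So $1\lesssim L(1,\operatorname{Ad}f)\lesssim1$, effectively ([Hoffstein-Lockhart 94] and its appendix). With $\omega_f=1/(4\pi\|f\|^2)$, this gives $1\lesssim V\omega_f\lesssim1$.

**The bound for $\beta(f)$.** Let $E(z,\sigma)$ be the real analytic Eisenstein series of level 1. Unfold it and use the Hecke operators prime to $p$. Up to gamma factors we get
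$$\int_XE(z,\sigma)|f|^2dx\,dy=\Big(\sum_{i\ge-n}c_ip^{-i\sigma}\Big)\sum_{p\nmid l}\frac{|a_l|^2}{l^{\sigma+1}},\qquad c_i\ge0.$$
The first factor grows by at most $N^\varepsilon$ between $\sigma=1$ and $\sigma=1+\varepsilon$. The residue at $1$ of the left side is $3\|f\|^2/\pi$, and that of the second factor is $\gtrsim1$. Since $\log^+|j|\ll E(z,1+\varepsilon)$, Deligne's bound gives $\beta(f)\lesssim1$.

**Definition of $A$.** For a cusp form $f$, put $I_f(z)=\sum_l a_le(lz)/l$. With $B=N/2s$, define
$$R(f)=\sum_{m\le B,\ p\nmid m}\frac{\mu(m)}m\sum_{b\bmod m}I_f(b/m),\qquad A(f)=V\omega_f\big(1-(1-a_p/p)R(f)\big).$$
For a newform,
$$\sum_{b\bmod m}I_f(b/m)=L(f,1)\sum_{r\mid m}\mu(r)\chi(r)a_{m/r}.\tag{13}$$
This proves assertion 1.

**Assertion 2.** The functional equation expresses $L(f,1)$ by two sums of length $\lesssim\sqrt N$. By (13), for fixed $\chi$, $|R(f)|$ is then bounded by a sum $\sum c_la_l/l$ of length $\lesssim B\sqrt N$ with $|c_l|\lesssim1$, up to a negligible error. The large sieve for $\Gamma_0(N)$ ([Iwaniec-Kowalski 04], Chapter 7) gives $\sum\omega_f|R(f)|^2\lesssim(1+B/\sqrt N)/N$ for each $\chi$. There are at most $N/s$ characters, so
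$$\sum_f|A(f)|^2\lesssim V(s+\sqrt N)/s^2\ll VN^{4/5}/s^2.$$

It remains to prove that $\sum_f|A(f)|^2\lesssim V$. For this it suffices that $|R(f)|\lesssim\|f\|$ for every cusp form on $\Gamma_1(N)$. Write
$$R(f)=\sum_{q\le B,\ p\nmid q}\xi_q\sum_{(b,q)=1}I_f(b/q),\qquad\xi_q\ll\frac{\log N}q.$$
Restrict to $Q\le q<2Q$, and cut each path from $b/q$ to $i\infty$ at height $y_Q=1/8Q^2$. Let $r_q(l)$ be the Ramanujan sum, so that $|r_q(l)|\le(l,q)$.

The lower pieces with denominator $q$ run into a single cusp of width $N$. In its standard coordinate they lie above height 2, on the verticals $Nb/q$ with $(b,q)=1$. Let $\|f\|_q$ be the norm of $f$ on the horoball of height 1 at this cusp. By Cauchy–Schwarz these pieces total
$$\ll\|f\|_q\Big(\sum_l r_q(l)^2e^{-4\pi l/N}/l\Big)^{1/2}\lesssim\sqrt q\,\|f\|_q.$$
The horoballs are disjoint, since $q\le N/2$. So the sum over $q$, with weights $\xi_q$, is $\lesssim\|f\|$.

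The upper pieces total $4\pi\int_{y\ge y_Q/2}\int_0^1f\bar\Psi\,dx\,dy$, where $\Psi=\sum_l\big(\sum_q\xi_qr_q(l)\big)e(lz)$. Parseval's formula gives $\int_0^1|\Psi|^2dx\lesssim1/y$. Since the fractions $b/q$ are $\gg Q^{-2}$ apart, we also have $|\Psi|\lesssim Q$. The region $y\ge1$ is harmless.

A dyadic strip covers $X$ with multiplicity $\ll1+1/(N\lambda(z))$, where $\lambda(z)$ is the minimum of the lattice $\mathbb Zz+\mathbb Z$. The part of the strip where $\lambda\le\lambda_0$ has Euclidean area $O(\lambda_0^2)$. So the integral of $|\Psi|^2$ times the multiplicity is $\lesssim1+Q^2/N^2$. By Cauchy–Schwarz the upper pieces are $\lesssim\|f\|$.

**Assertion 3.** Let $P=\sum(cz+c')^{-2}e(k\gamma z)$ be the Poincaré series over the bottom rows $(c,c')\equiv(0,a)\bmod N$. Projection onto $\mathcal F$ is a combination of diamond operators, of total mass at most 2, with each coefficient at most $2/s$. Also $a_l=\chi(l)\bar a_l$ for $p\nmid l$. By Petersson's formula, it is enough to show that
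$$\big(a_1-R+p^{-1}R\circ U_p\big)(U_p^iP)\tag{14}$$
is $\lesssim p^i/N$ after this projection, whenever $kp^i\le V$.

We have $R(U_p^iP)=\sum_m\frac{\mu(m)}m\sum_{b\bmod m'}I_P(b/m')$, where $m'=mp^i$. By decay at the cusps, each integral may be restricted to $N^{-O(1)}\le y\le N$. By Weil's bound for Kloosterman sums, we may then restrict to $|c|\le N^{O(1)}$.

*The term $c=0$.* It contributes to (14) only if $k=p^il$ with $p\nmid l$. Its contribution is then $\delta_{l=1}-l^{-1}\sum_{m\mid l,\,m\le B}\mu(m)$, which vanishes for $l\le B$. It occurs with weight at most $2/s$, and so gives $\lesssim1/(sB)\ll1/N$.

*The terms $c\ne0$.* Their contribution to $a_1(U_p^iP)$ is $\lesssim p^i/N^2$, as one sees by integrating absolute values at height $p^{-i}$. For $R(U_p^iP)$, put $\rho=cb+c'm'$.

If $\rho\ne0$, the term contributes $\ll\min\big(m'/|c\rho|,\ Nm'^2/\rho^2\big)$ to $I_P(b/m')$. So we may assume $|\rho|\le N^{O(1)}$. Put $g=(c/N,m')$. As $(b,c')$ varies, each value of $\rho$ occurs at most $g$ times, and $\rho=g\rho'$ with $\rho'\equiv am'/g\bmod N$. The total is therefore
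$$\lesssim p^i\sum_g\frac1{Ng}\sum_{\substack{m\le B,\ p\nmid m\\ g\mid m'}}\ \sum_{\substack{0<|\rho'|\le N^{O(1)}\\\rho'\equiv am'/g}}\frac1{|\rho'|}.$$
For fixed $g$, the number $p^e=(m'/g,N)$ does not depend on $m$. Each class $am'/g$ occurs at most $p^e$ times, and it is divisible by $p^e$. So the two inner sums are $O(\log N)$, and the total is $\lesssim p^i/N$.

If $\rho=0$, then $c\mid m'$, and so $N\mid p^i$. For each such $c$, the sum over $b$ is bounded by $k^{-1}\big|\sum e(k\overline{c'}/c)\big|$, where $c'$ runs over the units modulo $c$ that are congruent to $a$ modulo $N$. This is at most $(k,c/N)/k\le1$. These terms total $\lesssim1\le p^i/N$.

The same estimates with $i+1$ in place of $i$ bound the last term of (14). $\square$
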